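\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\def\de{\delta}
\def\Ga{\Gamma}
\def\Si{\Sigma}
\def\si{\sigma}
\def\th{\theta}
\def\ep{\varepsilon}
\def\R{\mathbb{R}}
\def\K{\mathbb{K}}
\def\cL{\mathcal{L}}

\begin{document}

\title[A comparison theorem for arbitrary polytopes]
{A comparison theorem for $f$-vectors \\ of arbitrary polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C(n,d)$ be the cyclic $d$-polytope on $n$ vertices. Bj\"orner showed
that for a simplicial $d$-polytope $P$ and $r<s$,
$$f_r(P)\le f_r(C(n,d))\quad\Longrightarrow\quad f_s(P)\le f_s(C(n,d)).$$
We prove this for all $d$-polytopes when $s=d-1$ and $n\ge d^3/2$, and when
$r\le\lfloor d/2\rfloor-2$ and $n$ is large. In every case it holds with
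$n+\lceil d/2\rceil$ in place of $n$ on the right. Kalai's generalized upper
bound conjecture is obtained for $n\ge d^3/2$.

The proofs rest on an inequality for subcomplexes of polytope boundaries,
given in Section 5. It also yields the sharp bounds for every ratio $f_s/f_r$,
and it settles Bj\"orner's conjecture that the $f$-vector of a polytope rises
in its first quarter and falls in its last.
\end{abstract}

\maketitle

\section{Introduction}

How many $s$-dimensional faces can a $d$-polytope have if the number of its
$r$-dimensional faces is given? For $r=0$ the maximum is provided by McMullen's
upper bound theorem \cite{McM}. For simplicial polytopes and any $r<s$,
Bj\"orner \cite{Bj2} proved that $f_r(P)\le f_r(C(n,d))$ implies
$f_s(P)\le f_s(C(n,d))$; the case $s=d-1$ goes back to Kalai \cite{Ka}.

When $r=0$, a perturbation of the vertices reduces the general problem to the
simplicial one. When $r>0$ this fails, since the perturbation may create new
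$r$-faces. Our main result is the following. Throughout, $d\ge3$ and
$\de=\lfloor d/2\rfloor$.

\begin{thm}\label{main}
Let $P$ be any $d$-polytope, let $0\le r<s<d<n$, and suppose that
$f_r(P)\le f_r(C(n,d))$. Then
$$f_s(P)\le f_s(C(n+\lceil d/2\rceil,d)).$$
Moreover, $f_s(P)\le f_s(C(n,d))$ holds in each of the following cases:
\begin{itemize}
\item[(a)] $s=d-1$ and $n\ge d^3/2$;
\item[(b)] $r\le\de-2$ and $n\ge n_0(d)$, a constant depending only on $d$.
\end{itemize}
\end{thm}

Kalai's \emph{generalized upper bound conjecture} (\cite{Ka}; see
\cite[Conjecture 1.2]{Hi2}) says that a $d$-polytope with at least as many
facets as $C(n,d)$ has at least as many faces of every dimension. We prove it
for all but finitely many $n$ in each dimension.

\begin{thm}\label{gubc}
Let $P$ be any $d$-polytope and let $n\ge d^3/2$. If
$f_{d-1}(P)\ge f_{d-1}(C(n,d))$, then $f_r(P)\ge f_r(C(n,d))$ for all $r$.
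\end{thm}

The closest earlier result for general polytopes is due to Hinman. Put
$$\mu_k=\binom{\lceil d/2\rceil}{d-1-k}+\binom{\lfloor d/2\rfloor}{d-1-k},$$
which is positive for $\de-1\le k\le d-1$. Answering a question of B\'ar\'any,
Hinman \cite{Hi1} used angle sums to show that
$f_k/\mu_k\ge f_{d-1}/\mu_{d-1}$. In \cite{Hi2} he showed that the constant
is optimal and added a curvature term. We compare any two face numbers.

\begin{thm}\label{ratio}
The $f$-vector of every $d$-polytope satisfies
$$\frac{f_{\de-1}}{\mu_{\de-1}}>\frac{f_{\de}}{\mu_{\de}}>\cdots>
\frac{f_{d-2}}{\mu_{d-2}}\ge\frac{f_{d-1}}{\mu_{d-1}}.$$
For $r<s<d$, the supremum of $f_s/f_r$ over all $d$-polytopes is
$\mu_s/\mu_r$ if $r\ge\de-1$, and is infinite otherwise.
\end{thm}

For instance, $f_2<4f_1$ for all $5$-polytopes. By polarity the theorem also
determines the infimum of each ratio. This takes the place of the lower bound
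half of the theorem in \cite{Bj2}, which is false for general polytopes, as
polars of cyclic polytopes show.

Another consequence is a conjecture of Bj\"orner
\cite[Conjecture 2.2]{Zi2}, who proved it for simplicial polytopes \cite{Bj1}.

\begin{cor}\label{quarter}
The $f$-vector of every $d$-polytope satisfies
$$f_0<f_1<\cdots<f_{\lceil (d-1)/4\rceil}\qquad\mbox{and}\qquad
f_{\lfloor 3(d-1)/4\rfloor}>\cdots>f_{d-1}.$$
\end{cor}

We do not obtain the exact comparison theorem in full. In particular, Kalai's
conjecture is left open for $n<d^3/2$.

The proofs replace the face ring by a module that counts the faces of an
arbitrary polytope and inherits a Lefschetz property from Karu's theorem
\cite{Kar}. From this module we extract substitutes for the $h$-vector,
adapting Kalai's method of algebraic shifting \cite{Ka}.

\section{Preliminaries}

See \cite{Zi1} for background on polytopes, and \cite{St} for face rings and
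$M$-sequences. For $0\le p\le\de$ put
$$\beta_{p,k}=\binom{d-p}{d-1-k}+\binom{p}{d-1-k},\qquad
H_p(n)=\binom{n-d-1+p}{p},$$
and let $\nu_p=2$ if $p<d/2$ and $\nu_p=1$ if $p=d/2$. Thus
$\mu_k=\beta_{\de,k}$. By convexity of binomial coefficients, $\beta_{p,k}$ is
nonincreasing in $p$. The cyclic polytope has $h_p=h_{d-p}=H_p(n)$, so that
\begin{equation}\label{cyc}
f_k(C(n,d))=\frac12\sum_{p=0}^{\de}\nu_pH_p(n)\beta_{p,k}.
\end{equation}
This equals $\binom n{k+1}$ for $k<\de$. For $k=d-1$ it equals
$\binom{n-\lceil d/2\rceil}{\de}+\binom{n-\de-1}{\lceil d/2\rceil-1}$.

\begin{lem}\label{binom}
Let $\de-1\le r<s<d$, $\lambda=\mu_r/\mu_s$ and $0\le p\le\de$. Then
\begin{itemize}
\item[(i)] $\binom p{d-1-r}\le\lambda\binom p{d-1-s}$;
\item[(ii)] $\beta_{p,r}\ge\lambda\beta_{p,s}$, strictly if $p<\de$ and
$r\le d-3$.
\end{itemize}
\end{lem}

\begin{proof}
The quotient $\binom a{d-1-r}/\binom a{d-1-s}$ is nondecreasing for
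$a\ge d-1-s$, and $\lambda$ lies between its values at $a=\de$ and $a=d-\de$.
This gives (i). For (ii) it suffices to treat $r=s-1$. With $j=d-1-s$ and
$\omega=\binom pj/\binom{d-p}j$ we have
\begin{equation}\label{quot}
(j+1)\frac{\beta_{p,s-1}}{\beta_{p,s}}
=\frac d2-j+\Bigl(\frac d2-p\Bigr)\frac{1-\omega}{1+\omega}.
\end{equation}
The right side is nonincreasing in $p$, and strictly decreasing if $j\ge1$.
\end{proof}

Wegner \cite{Weg} proved that the Kruskal--Katona inequalities hold for all
polytopal complexes. We use two consequences, for $k\ge1$, integers $n>k$ and
real $x\ge0$:
\begin{itemize}
\item[(W1)] If $f_{k-1}\le\binom nk$ then $f_k\le\binom n{k+1}$, and likewise
with both inequalities strict.
\item[(W2)] If $f_{k-1}=x^k/k!$ then $f_k\le x^{k+1}/(k+1)!$.
\end{itemize}

The \emph{density} of a family of $a$-subsets of a given set, or of degree $a$
monomials in given variables, is the proportion of all such objects that it
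contains. Double counting gives the following familiar facts. (For the second,
give the pair $(u,uz)$ the exponent of the variable $z$ in $uz$ as its weight.)
\begin{itemize}
\item[(D1)] Passing from a family of $a$-sets to all their $(a-1)$-subsets does
not lower the density.
\item[(D2)] Passing from a family of degree $a$ monomials to all their
multiples of degree $a+1$ does not lower the density.
\end{itemize}

Let $P\subset\R^d$ be a $d$-polytope with the origin in its interior, and let
$\Si$ be the fan of cones over its proper faces. We identify a subcomplex of
$\partial P$ with a subfan of $\Si$, so that $(k-1)$-faces are
$k$-dimensional cones. Let $A$ and $A_\si$ be the rings of polynomial functions
on $\R^d$ and on the span of a cone $\si$, with linear forms in degree one. Let
$\ell$ be the conewise linear function equal to $1$ on $\partial P$. The
polynomial ring $S=A[\ell]$ in $d+1$ variables acts on each $A_\si$ by
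restriction.

The \emph{minimal extension sheaf} $\cL$ of \cite{BBFK,BL} assigns to each
$\si\in\Si$ a finitely generated graded free $A_\si$-module $\cL_\si$, with
restriction maps to the faces of $\si$. For a subfan $K$, the $S$-module of
compatible families $(g_\si)_{\si\in K}$ is denoted $\cL(K)$. We need the
following properties.
\begin{itemize}
\item[(L1)] $\cL_0=\R$, and each map $\cL_\si\to\cL(\partial\si)$ is onto.
Hence every section over a subfan extends to $\Si$.
\item[(L2)] (Karu \cite{Kar}) The space $IH=\cL(\Si)/A_1\cL(\Si)$ lives in
degrees $0,\dots,d$, and $\ell^{d-2i}:IH_i\to IH_{d-i}$ is bijective for
$i\le\de$.
\end{itemize}

\section{The face module}

The module $\cL(\Si)$ is too large to count faces, so we pass to a quotient.
The construction is modelled on Brion's equivariant multiplicities and on his
description of the equivariant Chow groups of toric varieties \cite{Br}. A
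geometric counterpart is Weber's theorem \cite{Web} that intersection homology
maps onto the pure part of homology. We do not use these results, and $P$ need
not be rational.

Fix a triangulation $\hat\Si$ of $\Si$ without new rays. For a subfan $K$ of
$\Si$, let $R(K)$ be the ring of continuous functions on $K$ that are
polynomial on each cone of $\hat\Si$. This is the face ring of the
triangulation of $K$, so the restrictions $R(\si)\to R(\partial\si)$ are onto.
Since each $\cL_\si$ is free, induction on $\dim\si$ produces
degree-preserving $A_\si$-linear maps $\iota:\cL_\si\to R(\si)$ that commute
with restriction and extend the identity of $\cL_0=\R$.

For $\gamma\in\hat\Si$, let $\Phi_\gamma$ be the product of linear forms on the
span of $\gamma$ that define its facets. The forms are taken nonnegative on
$\gamma$, and are scaled so that their exterior product has Euclidean norm $1$.
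For $\si\in\Si$ and $f\in R(\si)$ define the rational function
$$I_\si(f)=\sum_{\gamma\subseteq\si,\ \dim\gamma=\dim\si}
\frac{f|_\gamma}{\Phi_\gamma},\qquad I_0(f)=f(0).$$
The map $I_\si$ is $A_\si$-linear and lowers degrees by $\dim\si$.

The poles of $I_\si(f)$ are simple and lie on hyperplanes. Let $z$ be a linear
form of norm $1$ on the span of $\si$. Then
\begin{equation}\label{res}
\bigl(z\,I_\si(f)\bigr)\big|_{z=0}=
\begin{cases}
I_\tau(f)&\mbox{if $z\ge0$ on $\si$ and $z$ defines a facet $\tau$,}\\
0&\mbox{if $z=0$ contains no facet of $\si$.}
\end{cases}
\end{equation}
Indeed, a cone $\gamma$ contributes only if it has a facet $\gamma'$ in $z=0$.
It then contributes $\pm f|_{\gamma'}/\Phi_{\gamma'}$, according to the sign of
$z$ on $\gamma$. The two contributions of an interior $\gamma'$ cancel. In
particular, $I_\si(f)$ is a polynomial if $I_\tau(f)=0$ for all facets $\tau$
of $\si$.

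For $g\in\cL(\Si)$ write $I_\si(g)=I_\si(\iota g_\si)$. The \emph{face module}
of a subcomplex $K$ of $\partial P$ is the graded $S$-module
$$M(K)=\cL(\Si)\big/\{g: I_\si(g)=0\mbox{ for all }\si\in K\}.$$

\begin{lem}\label{exact}
If $\si$ is a maximal cone of $K$, there is an exact sequence
$$0\to A_\si(-\dim\si)\to M(K)\to M(K\setminus\{\si\})\to0.$$
If $K$ is simplicial, then $M(K)$ is isomorphic to the face ring $\R[K]$, on
which $z\in S_1$ acts as $\sum_vz(v)x_v$.
\end{lem}

\begin{proof}
By (\ref{res}), $I_\si$ embeds the kernel in $A_\si(-\dim\si)$. For
surjectivity we construct $g^\si\in\cL(\Si)$ of degree $\dim\si$ that has
$I_\si(g^\si)=1$ and vanishes on all cones not containing $\si$.

For $\si=0$, extend $1\in\cL_0$. Otherwise choose a facet $\tau$ of $\si$, with
$z$ as in (\ref{res}). The element $z\cdot(g^\tau)_\si\in\cL_\si$ restricts to
zero on $\partial\si$. Extend it by zero to the cones not containing $\si$, and
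then by (L1) to a section $g^\si$ over $\Si$. Now $I_\si(g^\si)$ is a
polynomial of degree $0$, and by (\ref{res}) it equals $I_\tau(g^\tau)=1$.

If $K$ is simplicial, its cones are not subdivided, so $\iota$ embeds $M(K)$ in
$R(K)=\R[K]$. By the first part, the two have the same Hilbert series.
\end{proof}

We now extend scalars to $\K=\R(t_{ab}:1\le a,b\le d+1)$ without changing
notation. Let $\th_a=\sum_bt_{ab}z_b$, where $z_1,\dots,z_{d+1}$ is a real
basis of $S_1$. By (L2), for all integers $i\le\de$,
\begin{equation}\label{lef}
M(K)_{d-i}=\th_{d+1}^{\,d-2i}M(K)_i+(\th_1,\dots,\th_d)M(K)_{d-i-1}.
\end{equation}
For this asserts that a linear map is onto, and it is so when
$\th_1,\dots,\th_d$ are specialized to a basis of $A_1$ and $\th_{d+1}$ to
$\ell$.

Define $h_p(K)=\dim\bigl(M(K)/(\th_1,\dots,\th_d)M(K)\bigr)_p$. By
Lemma~\ref{exact},
\begin{equation}\label{sub}
h_p(K)\le h_p(K')+f_{p-1}(K)-f_{p-1}(K')\qquad\mbox{if }K'\subseteq K.
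\end{equation}

\begin{lem}\label{count}
For $1\le k\le d$, the degree $k$ part of $M(K)/(\th_1,\dots,\th_{k-1})M(K)$
has dimension $f_{k-1}(K)$. For $k=d$ the same holds in every degree $\ge d$.
\end{lem}

\begin{proof}
Consider the Koszul homology of $\th_1,\dots,\th_{k-1}$ on $A_\si(-j)$, where
$j=\dim\si$. If $j>k$, it vanishes in degree $k$. If $j=k$, the sequence is
regular, and the quotient is one-dimensional in each degree $\ge k$. If $j<k$,
the homology is an exterior algebra on $k-1-j$ generators of degree one,
shifted by $j$, so it vanishes in all degrees $\ge k$. Now apply the long exact
sequences coming from Lemma~\ref{exact}.
\end{proof}

\section{Substitutes for the $h$-vector}

For a simplicial polytope, a single symmetric vector determines all face
numbers. In general we need one vector for each dimension $s$, and half of the
symmetry survives.

\begin{prop}\label{yvec}
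To each subcomplex $K$ of $\partial P$ one can assign numbers $y_{p,s}(K)\ge0$,
for $0\le p\le d$ and $0\le s<d$, such that
\begin{itemize}
\item[(i)] $f_s(K)=\sum_py_{p,s}\binom{d-p}{d-1-s}$;
\item[(ii)] $y_{p,s}\le h_p(K)$, and $y_{p,s}\le y_{p,r}$ if $p-1\le r<s$;
\item[(iii)] $y_{d-p,s}\le y_{p,s}$ for $p\le\de$;
\item[(iv)] $y_{p,s}(K')\le y_{p,s}(K)$ if $K'\subseteq K$;
\item[(v)] $y_{0,d-1}(\partial P)=1$;
\item[(vi)] if $K$ is simplicial, then $(y_{0,d-1},\dots,y_{d,d-1})$ is zero or
an $M$-sequence.
\end{itemize}
\end{prop}

\begin{proof}
{\bf Step 1.} Let $e_0,e_1,\dots$ be minimal homogeneous generators of
$M(\partial P)$, defined over $\R$, of degrees $i_\alpha=\deg e_\alpha$. By
(\ref{lef}), $i_\alpha\le\de$. There is just one generator of degree $0$, which
we take to be the class $e_0$ of the section $g^0$.

A \emph{term} is a formal product
$\th_1^{u_1}\cdots\th_{d+1}^{u_{d+1}}e_\alpha$. Terms of equal degree are
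ordered as follows. At the first index $a$ where the exponents differ, the term
with the larger $u_a$ is the smaller one. Ties are broken by $\alpha$. A term
is \emph{standard} for $K$ if its image in $M(K)$ is not in the span of the
images of smaller terms.

Terms divisible by one of $\th_1,\dots,\th_j$ precede all others. Hence the
standard terms free of these variables form a basis of
$M(K)/(\th_1,\dots,\th_j)M(K)$. We claim:
\begin{itemize}
\item[(S1)] Divisors of standard terms are standard.
\item[(S2)] If $w$ is standard, $\th_b$ divides $w$ and $a<b$, then
$w\th_a/\th_b$ is standard.
\item[(S3)] In a standard term, $u_{d+1}\le d-2i_\alpha$.
\end{itemize}

The order is compatible with multiplication, which gives (S1).

Property (S2) is the usual stability of generic initial modules. To prove it,
let $w$ be a nonstandard term divisible by $\th_a$, and write
$w=\sum_{w'<w}c_{w'}w'$ in $M(K)$. Apply the derivation
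$\sum_ct_{bc}\,\partial/\partial t_{ac}$. It sends $\th_a$ to $\th_b$, and it
kills the other $\th$'s and all $e_\alpha$. The result expresses a nonzero
multiple of $w\th_b/\th_a$ through terms $w'$ and $w'\th_b/\th_a$, all of which
are smaller. So $w\th_b/\th_a$ is nonstandard, which proves (S2).

For (S3), apply (\ref{lef}) with $i=i_\alpha-1$. It expresses
$\th_{d+1}^{d-2i_\alpha+1}e_\alpha$ through terms that are divisible by one of
$\th_1,\dots,\th_d$ or by $\th_{d+1}^{d-2i_\alpha+2}$. These are smaller.

\smallskip
{\bf Step 2.} For $1\le k\le d$ and $i_\alpha\le p\le k$, let $U_k(\alpha,p)$
be the set of monomials $u$ of degree $k-p$ in $\th_k,\dots,\th_d$ for which
$u\,\th_{d+1}^{p-i_\alpha}e_\alpha$ is standard. Let $x_k(\alpha,p)$ be its
density among all $\binom{d-p}{d-k}$ such monomials, and put
$x_k(\alpha,p)=0$ for other $p$. Define
$$y_{p,s}=\sum_\alpha x_{s+1}(\alpha,p).$$
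Then (i) is Lemma~\ref{count}, and $y_{p,s}\le h_p(K)$ follows from (S1). A
term that is standard for $K'$ is standard for $K$, which gives (iv).

Encode a monomial $\th_{j_1}\cdots\th_{j_{k-p}}$ with
$k\le j_1\le\dots\le j_{k-p}\le d$ by the set of numbers $j_t-k+t$. This is a
bijection onto the $(k-p)$-subsets of $\{1,\dots,d-p\}$. Deleting the $t$-th
element of the set, and replacing $k$ by $k-1$, amounts to deleting $\th_{j_t}$
and lowering $j_1,\dots,j_{t-1}$ by one. By (S1) and (S2) this takes
$U_k(\alpha,p)$ into $U_{k-1}(\alpha,p)$. So (D1) gives
$x_k(\alpha,p)\le x_{k-1}(\alpha,p)$ for $p<k$, and (ii) follows.

If $p\ge i_\alpha$ and $u\in U_k(\alpha,p+1)$, then by (S2) we have
$u\th_a\in U_k(\alpha,p)$ for all $k\le a\le d$. By (D2), $x_k(\alpha,p)$ is
therefore nonincreasing for $p\ge i_\alpha$. By (S3), $x_k(\alpha,d-p)$
vanishes unless $i_\alpha\le p$. This proves (iii).

\smallskip
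{\bf Step 3.} If (v) fails, then
$\th_d^de_0\in(\th_1,\dots,\th_{d-1})M(\partial P)$. Apply $I_\si$ for a
$d$-dimensional cone $\si$, and evaluate at the point of its span where
$\th_1=\dots=\th_{d-1}=0$ and $\th_d=1$. No nonzero real homogeneous polynomial
vanishes at this generic point. So the evaluation is defined, and it gives
$I_\si(1)=0$. Repeated use of (\ref{res}) then gives $I_0(1)=0$, which is
false.

For (vi), let $B=\K[K]/(\th_1,\dots,\th_{d-1})$. By the choice of the order,
$$\sum_{q\le p}y_{q,d-1}=\dim\th_d^{d-p}B_p.$$
For $t\ge d$ the map $\th_d:B_t\to B_{t+1}$ is onto by (\ref{lef}), and hence
bijective by Lemma~\ref{count}. So the displayed number is $\dim\bar B_p$,
where $\bar B$ is $B$ modulo the elements killed by a power of $\th_d$. Thus
$y_{p,d-1}$ is the Hilbert function of $\bar B/\th_d\bar B$, an algebra
generated in degree one.
\end{proof}

\section{Subcomplexes}

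The following inequality is used in all proofs of the next section.

\begin{thm}\label{key}
Let $K$ be a subcomplex of the boundary of a $d$-polytope, let
$\de-1\le r<s<d$, and put $\lambda=\mu_r/\mu_s$. Then
$$f_r(K)-\lambda f_s(K)\ \ge\
\sum_{p<\de}y_{p,s}(K)\,(\beta_{p,r}-\lambda\beta_{p,s})\ \ge\ 0.$$
\end{thm}

\begin{proof}
Put $w_p=\binom{d-p}{d-1-r}-\lambda\binom{d-p}{d-1-s}$. The first binomial
coefficient vanishes for $p>r+1$. So parts (i) and (ii) of
Proposition~\ref{yvec} give
$$f_r(K)-\lambda f_s(K)\ge\sum_{p=0}^dy_{p,s}w_p.$$
For $p\le\de$ we have $w_{d-p}\le0$ by Lemma~\ref{binom}(i), and
$y_{d-p,s}\le y_{p,s}$. Therefore
$$y_{p,s}w_p+y_{d-p,s}w_{d-p}\ge y_{p,s}(w_p+w_{d-p})
=y_{p,s}(\beta_{p,r}-\lambda\beta_{p,s}).$$
The last factor is nonnegative by Lemma~\ref{binom}(ii), and it is zero for
$p=\de$. Now sum over $p$.
\end{proof}

\section{Polytopes}

\noindent{\em Proof of Theorem \ref{ratio}.}\;
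The inequalities follow from Theorem~\ref{key}. They are strict for $r\le d-3$
by Lemma~\ref{binom}(ii), because $y_{0,s}(\partial P)\ge1$ by
Proposition~\ref{yvec}(ii) and (v).

Apply them to $C(n,d)$, whose values of $f_{\de-1}$ and $f_{d-1}$ were recalled
in Section 2. Since $\mu_{d-1}=2$, and $\mu_{\de-1}$ is $2$ for even $d$ and
$1$ for odd $d$, we get
\begin{equation}\label{sand}
\binom{n-\lceil d/2\rceil}{\de}\le\frac{\mu_{\de-1}}{\mu_k}f_k(C(n,d))
\le\binom n\de\qquad(\de-1\le k<d).
\end{equation}
So as $n\to\infty$, the ratio $f_s/f_r$ for $C(n,d)$ tends to $\mu_s/\mu_r$ if
$r\ge\de-1$, and to infinity otherwise.
\hfill$\Box$

\medskip
\noindent{\em Proof of Corollary \ref{quarter}.}\;
Let $0\le j\le(d-2)/4$. By Theorem~\ref{ratio} and (\ref{quot}),
$$\frac{f_{d-2-j}}{f_{d-1-j}}\ge\frac{\mu_{d-2-j}}{\mu_{d-1-j}}
\ge\frac{d/2-j}{j+1}\ge1.$$
The first inequality is strict if $j\ge1$, and the last is strict if $j=0$.
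This gives the decreasing chain. The increasing chain follows by polarity.
\hfill$\Box$

\medskip
\noindent{\em Proof of the first assertion of Theorem \ref{main}.}\;
By (W1) we may assume that $r\ge\de-1$. Then Theorem~\ref{ratio} and
(\ref{sand}) give
$$\frac{f_s(P)}{\mu_s}\le\frac{f_r(P)}{\mu_r}
\le\frac1{\mu_{\de-1}}\binom n\de
\le\frac{f_s(C(n+\lceil d/2\rceil,d))}{\mu_s}.\eqno\Box$$

\medskip
\noindent{\em Proof of Theorems \ref{gubc} and \ref{main}(a).}\;
Write $C=C(n,d)$ and suppose that $f_{d-1}(P)\ge f_{d-1}(C)$. By (W1), both
statements follow once we show, for $\de-1\le r\le d-2$, that
\begin{equation}\label{goal}
f_r(P)-f_r(C)\ge\frac{\mu_r}2\bigl(f_{d-1}(P)-f_{d-1}(C)\bigr).
\end{equation}
The idea is to discard the facets that are not simplices, so that Macaulay's
theorem applies. Their extra ridges make up for the loss.

\smallskip
{\bf Step 1.} Let $E$ be the number of facets of $P$ that are not simplices.
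Counting ridges gives $2f_{d-2}(P)\ge df_{d-1}(P)+E$. Let $\Ga$ be the complex
of all simplex faces in $\partial P$. For $0\le p\le\de$ put
$$\pi_p=\nu_pH_p(n),\qquad\kappa_p=\frac{\beta_{p,r}-\mu_r}2,\qquad
\ep_p=1-\frac{y_{p,d-1}(\Ga)}{H_p(n)}.$$
The $\kappa_p$ are nonincreasing, and $\kappa_\de=0$. By (\ref{cyc}),
\begin{equation}\label{cc}
f_{d-1}(C)=\sum\pi_p,\qquad
f_r(C)=\frac{\mu_r}2f_{d-1}(C)+\sum\pi_p\kappa_p.
\end{equation}

Apply Theorem~\ref{key} with $s=d-2$. Here $\beta_{p,d-2}=\mu_{d-2}=d$, and
$y_{p,d-2}(\partial P)\ge y_{p,d-1}(\Ga)$ by Proposition~\ref{yvec}(ii) and
(iv). We obtain
$$f_r(P)\ge\frac{\mu_r}2f_{d-1}(P)+\frac{\mu_r}{2d}E
+\sum\pi_p\kappa_p(1-\ep_p).$$
(For $r=d-2$ this is just the count of ridges.) So (\ref{goal}) follows from
\begin{equation}\label{goal2}
\sum\pi_p\kappa_p\ep_p\le\frac{\mu_r}{2d}E.
\end{equation}
Also, Proposition~\ref{yvec}(i) and (iii) give
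$f_{d-1}(P)-E=f_{d-1}(\Ga)\le\sum\pi_p(1-\ep_p)$, whence
\begin{equation}\label{epsE}
\sum\pi_p\ep_p\le E.
\end{equation}

\smallskip
{\bf Step 2.} We use a sign-change argument, as in \cite{Bj2}. If no $\ep_p$ is
positive, (\ref{goal2}) is clear. Otherwise let $t$ be minimal with $\ep_t>0$.
We claim that $\ep_t\le\ep_{t+1}\le\dots\le\ep_\de$.

If $t=0$, then all $\ep_p$ equal $1$ by Proposition~\ref{yvec}(vi). Let
$t\ge1$. By Macaulay's theorem, the $M$-sequence $y_{p,d-1}(\Ga)$ counts by
degree an order ideal of monomials that is a reverse lexicographic initial
segment in each degree. Now $H_p(n)$ is the number of degree $p$ monomials in
$n-d$ variables. Since $\ep_t>0$, the members of the order ideal of degree
$\ge t$ involve only the first $n-d$ variables. The claim is then (D2), applied
to the complement.

Let $\kappa^*$ be the mean of $\kappa_t,\dots,\kappa_\de$ with weights $\pi_p$.
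For $p<t$ we have $\kappa_p\ge\kappa^*$ and $\ep_p\le0$. For $p\ge t$ the
sequences $\kappa_p$ and $\ep_p$ are oppositely ordered, so Chebyshev's sum
inequality applies. With (\ref{epsE}) this gives
$$\sum\pi_p\kappa_p\ep_p\le\kappa^*\sum\pi_p\ep_p\le\kappa^*E.$$

Finally, $\kappa^*$ is at most the weighted mean of all the $\kappa_p$. By
(\ref{cc}) and (\ref{sand}),
$$\kappa^*\le\frac{f_r(C)}{f_{d-1}(C)}-\frac{\mu_r}2
\le\frac{\mu_r}2\left(\binom n\de\Big/\binom{n-\lceil d/2\rceil}\de-1\right).$$
For $n\ge d^3/2$ we have $n-\de\ge d^2(d+1)/4$, and hence
$$\binom{n-\lceil d/2\rceil}\de\Big/\binom n\de
\ge1-\frac{\de\lceil d/2\rceil}{n-\de}\ge\frac d{d+1}.$$
Thus $\kappa^*\le\mu_r/(2d)$, which proves (\ref{goal2}).
\hfill$\Box$

\medskip
\noindent{\em Proof of Theorem \ref{main}(b).}\;
Put $k=\de-1$. By (W1) we may assume that $r=k-1$ and $s\ge\de$. The case $k=1$
is the upper bound theorem, so let $k\ge2$. Suppose that for arbitrarily large
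$n$ there is a $d$-polytope $P$ with
$$a_0:=f_{k-1}(P)\le\binom nk\qquad\mbox{and}\qquad f_s(P)>f_s(C(n,d)).$$
By Theorem~\ref{ratio} and (\ref{sand}),
$b_0:=f_k(P)\ge(1-o(1))n^{k+1}/(k+1)!$.

Fix a small $\ep>0$. Constants implied by $O(\cdot)$ depend only on $d$, and
$o(1)$ refers to $n\to\infty$ with $\ep$ fixed. We first find an almost
complete subcomplex, by a degree argument like Keevash's for set systems
\cite{Ke}.

\smallskip
{\bf Step 1.} Define the convex function $\phi$ by
$\phi(x^k/k!)=x^{k+1}/(k+1)!$. Then $\phi'(x^k/k!)=x/k$. For a set $X$ of
vertices, let $a(X)$ and $b(X)$ count the $(k-1)$-faces and the $k$-faces of
$P$ with all vertices in $X$. Choose an inclusion-minimal $X$ that maximizes
$b(X)-(1-\ep)\phi(a(X))$. Write $a=a(X)$, $b=b(X)$ and $N=|X|$.

By (W2) and maximality,
$$\ep\phi(a)\ge b-(1-\ep)\phi(a)\ge b_0-(1-\ep)\phi(a_0)
\ge(\ep-o(1))\frac{n^{k+1}}{(k+1)!}.$$
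Thus $a\sim n^k/k!$. The middle inequality also gives
\begin{equation}\label{out}
b_0-b\le(1-\ep)\frac nk(a_0-a),
\end{equation}
so $b\sim n^{k+1}/(k+1)!$.

For $v\in X$, let $a_v$ and $b_v$ count those of these faces that contain $v$.
Let $c_v$ count those of the $b_v$ faces that are pyramids with apex $v$. A
$k$-face through $v$ is determined by any one of its facets that avoids $v$. It
has at least two such facets unless it is a pyramid with apex $v$. Hence
$$b_v\le2b_v-c_v\le a.$$
By the choice of $X$,
$$b_v>(1-\ep)\bigl(\phi(a)-\phi(a-a_v)\bigr)\ge(1-\ep)a_v\,\phi(a)/a.$$
It follows that $0<a_v=O(n^{k-1})$. The first inequality then gives
$b_v\ge(1-\ep-o(1))\frac nka_v$.

Write $a_v=x^{k-1}/(k-1)!$. Applying (W2) in the vertex figure at $v$, we get
$b_v\le\frac xka_v$, so $x\ge(1-2\ep)n$. Therefore
$$a_v\ge(1-O(\ep))\frac{n^{k-1}}{(k-1)!},\qquad
c_v\ge2b_v-a\ge(1-O(\ep))\frac{n^k}{k!}.$$
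A $k$-polytope has at most $k+1$ apexes, so $\sum_vc_v\le(k+1)b$. We conclude
that $N\le(1+O(\ep))n$.

\smallskip
{\bf Step 2.} Let $\Ga$ be the complex of simplex faces with vertices in $X$.
Call a subset of $X$ \emph{missing} if it is not a face of $\Ga$. Let $D$ and
$D'$ be the numbers of missing $k$-sets and missing $(k+1)$-sets.

Suppose that a $j$-face $F$ is not a simplex, and let $v$ be a vertex of $F$.
Triangulate $F$ without new vertices so that all maximal simplices contain $v$.
There is an interior $(j-1)$-simplex, and it contains $v$. So $F$ is the
smallest face containing some $j$-set of vertices that includes $v$, and this
set is not the vertex set of a face.

Consequently, at most $D\le\binom Nk$ of the $b$ faces are not simplices. The
same is true of at most $\binom N{k-1}$ of the $a$ faces, and of at most
$\binom N{k-2}$ of the $a_v$ faces. By Step 1 it follows that $N\ge(1-o(1))n$,
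that $D'=O(\ep n^{k+1})$, and that each $v\in X$ lies in
$D_v=O(\ep n^{k-1})$ missing $k$-sets.

Put $\eta=\ep^{1/(k-1)}$. If a $(k+1)$-set has at least $k$ missing
$k$-subsets, then it has an element $v$ such that all its $k$-subsets through
$v$ are missing. For given $v$ there are $O(\eta nD_v)$ such $(k+1)$-sets, by
(W2). Counting pairs consisting of a missing $k$-set and a $(k+1)$-set that
contains it, we get $(N-k)D\le(k-1)D'+O(\eta nD)$. Thus
\begin{equation}\label{miss}
D'\ge(1-O(\eta))\frac n{k-1}D.
\end{equation}

Choose a $d$-set $Y\subseteq X$ at random. It contains a missing $(k+1)$-set
with probability $O(\ep)$, and on average it meets $O(D'/n)$ missing
$(k+1)$-sets. So we can fix a $Y$ that contains none of them and meets only
$O(D'/n)$. This $Y$ is affinely independent. Otherwise the smaller part of a
Radon partition would have at most $\de=k+1$ elements and would not span a
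face.

Since $Y$ is independent, $\K[\Ga]/(\th_1,\dots,\th_d)$ is generated by the
$N-d$ variables outside $Y$. Missing sets disjoint from $Y$ give monomials that
vanish. By Lemma~\ref{exact},
\begin{equation}\label{hG}
h_p(\Ga)\le H_p(N)\quad(p\le k),\qquad
h_{k+1}(\Ga)\le H_{k+1}(N)-(1-o(1))D'.
\end{equation}

\smallskip
{\bf Step 3.} Put $T=\binom nk-f_{k-1}(\Ga)$. Then
$$T\ge a_0-f_{k-1}(\Ga)\ge a_0-a\ge0,\qquad D-T=\binom Nk-\binom nk.$$
Compare the increments $H_p(x)-H_p(x-1)=H_{p-1}(x)$ with
$\binom xk-\binom{x-1}k$, for $x$ between $n$ and $N$. This gives
$|H_p(N)-H_p(n)|=O(D+T)$ for $p\le k$. Treating $N\ge n$ and $N<n$ separately,
it also gives
$$H_{k+1}(N)-H_{k+1}(n)\le(1+O(\ep))\frac nkD-(1-o(1))\frac nkT.$$

By (\ref{out}) and Step 2, $f_k(P)-f_k(\Ga)\le(1-\ep)\frac nkT+D$. Combining
these estimates with (\ref{sub}), (\ref{miss}) and (\ref{hG}), we find
$$h_{\de}(\partial P)-H_{\de}(n)\le
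-\Bigl(\frac1{k-1}-\frac1k-O(\eta)\Bigr)nD-(\ep-o(1))\frac nkT.$$
For small $\ep$ and large $n$ this is at most $-cn(D+T)$, where $c>0$ does not
depend on $n$.

The faces of $P$ outside $\Ga$ correspond to a subcomplex of the boundary of
the polar polytope. Since $d-k\ge\de-1$, Theorem~\ref{key} for that subcomplex
gives $f_{p-1}(P)-f_{p-1}(\Ga)=O(T)$ for $1\le p\le k$. By (\ref{sub}) and
(\ref{hG}),
$$h_p(\partial P)-H_p(n)\le O(D+T)\qquad(p<\de).$$

Finally, Proposition~\ref{yvec}(i)--(iii) and (\ref{cyc}) yield
\begin{align*}
f_s(P)-f_s(C(n,d))
&\le\frac12\sum_{p=0}^\de\nu_p\beta_{p,s}\bigl(h_p(\partial P)-H_p(n)\bigr)\\
&\le\Bigl(O(1)-\frac{cn}2\Bigr)(D+T).
\end{align*}
For large $n$ the right side is not positive, a contradiction.
\hfill$\Box$

\medskip
{\bf Remark:} We expect that the summand $\lceil d/2\rceil$ in
Theorem~\ref{main} can always be dropped. The obstacle is that the face module
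of a nonsimplicial complex comes with no ring structure, so Macaulay's theorem
does not apply to it. Both exact results above get around this by showing that
few of the relevant faces fail to be simplices. We have no such argument for
small $n$, or for $\de-1\le r<s\le d-2$.

\end{document}
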